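# The spectral gap of the moduli space of flat SU(N) connections in large rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a closed hyperbolic surface, and let $M_N$ be the moduli space of irreducible flat $SU(N)$ connections on $X$ with its $L^2$ metric. We prove that, as $N\to\infty$, the spectral gap of $M_N$ is asymptotic to $N\ell/\pi$, where $\ell$ is the length of the shortest closed geodesic of $X$. In particular, in every genus $g\ge2$ the Atiyah–Bott–Goldman measure satisfies a Poincaré inequality with constant of order $1/N$. The corresponding inequality on the representation variety in $SU(N)^{2g}$ is also derived.

## 1. Introduction

Let $X=\Gamma\backslash\mathbb H$ be a closed oriented surface of genus $g\ge2$ and curvature $-1$, and let $\ell$ be the length of its shortest closed geodesic. Let $M=M_N$ be the connected manifold of conjugacy classes of irreducible representations $\rho:\Gamma\to SU(N)$. A tangent vector at $\rho$ is a harmonic 1-form $v$ with values in the flat $\mathfrak{su}(N)$ bundle. The norm $\|v\|^2=\int_X|v|^2$, with $|Y|^2=\operatorname{tr}YY^*$, defines the standard Kähler metric of $M$. This metric is incomplete and has finite volume. Its normalized volume $\mu$ is the Atiyah–Bott–Goldman measure [1], [7]. We study

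$$\lambda_1(M)=\inf\Big\{\frac{\mu(|\nabla f|^2)}{\operatorname{Var}_\mu(f)}:\ f\in C^\infty(M)\cap L^2(\mu)\ \text{nonconstant}\Big\}.\tag{1.1}$$

No condition is imposed on $f$ near the reducible representations.

For free groups the analogue of $\mu$ comes from Haar measure on $SU(N)^r$, whose gap of order $N$ is a basic tool of random matrix theory. Shen, Zhu and Zhu [15] obtained a gap of this order for lattice Yang–Mills measures at strong coupling. The measure $\mu$ lies at the opposite extreme, being the zero coupling limit [14], [17]. For it, Magee [10], [11] found the large $N$ behaviour of expected traces, and Dahlqvist [4] treated the large $N$ limit of Wilson loops. These results concern particular observables. To our knowledge, no lower bound on (1.1) uniform in $N$ has appeared. The curvature of $M$ was computed by Zograf and Takhtajan [18], but the Ricci tensor contains a term with no evident sign, and the formula is singular at the reducible representations.

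A graph shows what to expect. On a finite graph of girth $k$, the Peter–Weyl theorem shows that gauge invariant functions of the edge variables have gap $k(N^2-1)/N$. It is attained by the trace around a shortest cycle (cf. [9]). Our main result is the corresponding statement for $X$.

**Theorem 1.1.** *For every $X$ as above,*
$$\lim_{N\to\infty}\frac{\lambda_1(M_N)}{N}=\frac{\ell}{\pi}.$$

The first task is to show that functions of low energy cannot concentrate on atypical representations. Let $\Box$ be the nonnegative Laplacian of the flat bundle of traceless matrices. Let $L=\log\det\Box$ be its zeta-regularized log-determinant, a smooth function on $M$, and let $\Delta=\operatorname{div}\nabla$ on $M$. We write $A\lesssim B$ for $A\le C(\log N)^CB$, with $C$ independent of $N$ and $\rho$.

**Theorem 1.2.** *For large $N$, the function $\Lambda\ge N$ defined in (2.7) satisfies, everywhere on $M$,*
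$$\Delta L\ge2\Lambda-CN(\log N)^4,\qquad|\nabla L|^2\lesssim\Lambda,\qquad N\|\Box^{-1}\|_{op}\lesssim\Lambda.\tag{1.2}$$
*Hence, for compactly supported Lipschitz $u$,*
$$\mu(\Lambda u^2)\lesssim\mu(|\nabla u|^2)+N\mu(u^2).\tag{1.3}$$

Where $\Lambda$ is small, the geometry of $M$ can be computed on $\mathbb H$. This gives the lower bound of Theorem 1.1 in a stronger form.

**Theorem 1.3.** *Let $\varepsilon>0$ and let $N$ be large. Every smooth 1-form $\alpha\in L^2(\mu)$ on $M$ satisfies*
$$Q(\alpha):=\mu(|d\alpha|^2+|d^*\alpha|^2)\ge(\ell/\pi-\varepsilon)N\mu(|\alpha|^2).$$

**Remark.** 1) Controlling one region by a drift inequality, and joining this by a cut-off to an estimate on the rest, is the scheme of Wang [16; Theorems 1.1 and 1.2]. See [3] for its Lyapunov function form. The exchange of two derivatives in the proof of Proposition 2.1 is Matsushima's device [12].

2) We do not treat higher eigenvalues or the logarithmic Sobolev inequality.

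Section 2 proves these theorems, and Section 3 transfers the gap to $SU(N)^{2g}$.

## 2. Proofs

Throughout, $N$ is large and $\tau=(\log N)^2$. Constants $C$ depend on $X$ and on parameters already fixed, never on $N$ or $\rho$.

Let $V$ be the flat bundle of traceless matrices. Sections and forms are lifted to $\mathbb H$, so that $\gamma^*b=\rho(\gamma)b\rho(\gamma)^{-1}$. A $(1,0)$-form is identified with its coefficient in a unit coframe. Integrals over $X$ are taken over a compact fundamental polygon $\mathcal F$.

Put $D=\sqrt2\,\partial$, so that $D^*D=\Box$, and put $G=\Box^{-1}$. Let $\phi_k$ be an orthonormal basis of Hermitian eigensections of $\Box$, with eigenvalues $0<\sigma_1\le\sigma_2\le\cdots$. Let $P$ be the projection onto the space $\mathcal H=\ker D^*$ of holomorphic 1-forms, which has dimension $(g-1)(N^2-1)$. In sums, $b$ and $c$ run over an orthonormal basis of $\mathcal H$. Set
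$$A_k=\operatorname{ad}\phi_k,\qquad T_k=PA_kP,\qquad u_{bc}=bc^*-c^*b,\qquad\beta=\sum_bu_{bb}.$$
Then $\langle u_{bc},\phi_k\rangle=\langle T_kb,c\rangle$.

We use two results of Zograf and Takhtajan [18], the second being a form of Quillen's theorem [13]. In our normalization, the scalar curvature of $M$ is $4\sum_k\sigma_k^{-1}(\operatorname{Tr}T_k^2+(\operatorname{Tr}T_k)^2)$, and the Ricci form is $\frac N\pi\omega+i\partial\bar\partial L$, where $\omega$ is the Kähler form. With $q(t)=\sum_ke^{-t\sigma_k}\operatorname{Tr}T_k^2$, taking the trace gives
$$\tfrac14\Delta L=\int_0^\infty q(t)\,dt+\langle G\beta,\beta\rangle-\frac{(g-1)N(N^2-1)}{2\pi}.\tag{2.1}$$

Let $p_t$ be the heat kernel of $\mathbb H$. Its two-sided bounds and the parabolic Harnack inequality [5] give, for $t\ge1$, $s\in[t+1,t+2]$ and $d(y,y')\le1$,
$$p_t\le Ce^{-t/4},\qquad\sum_\gamma p_t(x,\gamma y)\le C,\qquad p_t(x,y)\le Cp_s(x,y').\tag{2.2}$$
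They also give $p_t(x,\gamma x)\le Cp_1(x,\gamma x)$ for $t\le1$, $\gamma\ne1$, and $\sum_\gamma p_t(x,\gamma x)d(x,\gamma x)^2\le Ct^2$ for all $t$. By the method of images,
$$\begin{aligned}h(t)&:=\sum_ke^{-t\sigma_k}=\int_X\sum_\gamma p_t(x,\gamma x)\big(|\operatorname{tr}\rho(\gamma)|^2-1\big)dx,\\ \psi_t(x)&:=\sum_ke^{-t\sigma_k}\phi_k(x)^2=\sum_\gamma p_t(x,\gamma x)\big(\overline{\operatorname{tr}\rho(\gamma)}\,\rho(\gamma)-N^{-1}\big).\end{aligned}\tag{2.3}$$

Since $V$ is flat, local elliptic estimates do not depend on $N$ or $\rho$. In particular $|b(x)|\le C\|b\|$ on $\mathcal H$, and $|\phi_k(x)|^2\le Ce^{\sigma_k}$. Let $\|\cdot\|_\infty$ be the supremum of the pointwise operator norm. By (2.3) and Cauchy–Schwarz, $h(1)\le CN^2$, and for $t\ge2$,
$$\sum_ke^{-t\sigma_k}A_k^2\le4\|\psi_t\|_\infty\le C\min\big\{h(t-1),(1+h(t-1))^{1/2}\big\}.\tag{2.4}$$

Let $R,R'$ be linear maps from $\mathcal H$ to $N\times N$ matrices, of norm at most $C$. Let $\mathcal K(Y)$ be either $\sum_bR(b)YR'(b)^*$ or $\sum_bR(b)^*YR'(b)$. Then
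$$\|\mathcal K(Y)\|_{op}\le CN\|Y\|_{op},\qquad\|\mathcal K\|_{HS}=\|RR'^*\|_{HS}\le CN.\tag{2.5}$$
For the first bound, use Cauchy–Schwarz and note that $b\mapsto R(b)v$ and $b\mapsto v^*R(b)$ have rank at most $N$ for $v\in\mathbb C^N$.

In the disc model, $e_n=\sqrt{n/2\pi}\,y^{n-1}dy$ $(n\ge1)$ is an orthonormal basis of the $L^2$ holomorphic 1-forms. The Bergman kernel $B_0(x,y)=\sum_ne_n(x)\overline{e_n(y)}$ has modulus $(4\pi)^{-1}\cosh^{-2}(d(x,y)/2)$. Solving the Poisson equation in the disc gives
$$\int_0^\infty\!\!\int_{\mathbb H}p_t(w,y)|e_n(y)|^2dy\,dt=\frac{1-|w|^{2n}}{4\pi n}.\tag{2.6}$$

Finally, put
$$m_1(x,y)=\sum_bb(x)b(y)^*,\qquad m_2(x,y)=\sum_bb(y)^*b(x),\qquad r_i=m_i-NB_0\,\mathrm{Id},$$
and define
$$E(t)=\int_X\!\int_{\mathbb H}p_t\,(|r_1|^2+|r_2|^2)\,dy\,dx,\qquad\Lambda=N+\langle G\beta,\beta\rangle+\int_0^\tau E+\int_\tau^\infty q.\tag{2.7}$$
The $r_i$ are holomorphic in $x$ and antiholomorphic in $y$. So the mean value inequality gives
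$$|r_i(x,y)|^2\le C\Lambda\quad\text{when }d(x,y)\text{ is bounded}.\tag{2.8}$$

**Proof of Theorem 1.2.** a) *Traces.* Equivariance of $b$ gives
$$|\operatorname{tr}(m_1(x,\gamma x)\rho(\gamma))|=\Big|\sum_b\operatorname{tr}(b(x)\rho(\gamma)b(x)^*)\Big|=|\operatorname{tr}(m_2(x,x)\rho(\gamma))|.\tag{2.9}$$
For $\gamma\ne1$ we have $|B_0(x,\gamma x)|\le B_0(x,x)\cosh^{-2}(\ell/2)$. Inserting $m_i=NB_0+r_i$ into (2.9), we get
$$N|\operatorname{tr}\rho(\gamma)|^2\le C\big(|r_1(x,\gamma x)|^2+|r_2(x,x)|^2\big),\qquad\gamma\ne1.\tag{2.10}$$
Let $H(t)=\int_X\sum_{\gamma\ne1}p_t(x,\gamma x)|\operatorname{tr}\rho(\gamma)|^2dx$. Apply the mean value inequality on disjoint balls around the points $\gamma x$, and then (2.2). This yields
$$H(t)\le C\Lambda/N\quad(0<t\le\tau-2),\qquad h(t)\le C\Lambda/N+CN^2e^{-t/4}\quad(t\ge1).\tag{2.11}$$
The second bound extends beyond $\tau-2$ because $h$ decreases. In particular $h(\tau/2)\le C\Lambda/N$.

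b) *The Laplacian of $L$.* We have $q(t)=\sum_{b,c}\langle e^{-t\Box}u_{bc},u_{bc}\rangle$. Unfolding the heat kernel and expanding the commutators gives
$$q(t)=\int_X\!\int_{\mathbb H}p_t\,\big(|m_1|^2+|m_2|^2-\langle B,B^\sharp\rangle-\langle B,B^\flat\rangle\big)\,dy\,dx.\tag{2.12}$$
Here $B(x,y)_{ij,lk}=\sum_bb(x)_{ij}\overline{b(y)_{lk}}$ is the kernel of $P$. The operation $\sharp$ exchanges the first and fourth indices, and $\flat$ the second and third.

We first bound the last two terms. Let $B_s=e^{-sDD^*}$ and $S_s=B_s-P$, so that $S_s\ge0$ and $\operatorname{Tr}S_s=h(s)$. For $s\ge2$, the kernels $B(x,y)$ and $S_s(x,y)$ have operator norm at most $C$, and $\|S_s(x,y)\|_{HS}^2\le Ch(s-1)$.

Moreover $B_s(x,y)=\sum_\gamma k_\gamma(\operatorname{Ad}\rho(\gamma)-\Pi_0)$, where $\Pi_0$ projects onto scalar matrices. We have $\sum|k_\gamma|\le Cs$, by the identity $B_s=B_1-\int_1^sDe^{-r\Box}D^*dr$. The operator $(\operatorname{Ad}\rho(\gamma))^\sharp$ has rank one and norm $N$, and $\Pi_0^\sharp=\mathrm{Id}/N$. So $B_s(x,y)^\sharp$ has trace norm at most $CNs$. Therefore
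$$|\langle B,B^\sharp\rangle|=|\langle B,B_s^\sharp\rangle-\langle B_s^\sharp,S_s\rangle+\langle S_s^\sharp,S_s\rangle|\le C(Ns+h(s-1)).\tag{2.13}$$
The same holds for $\flat$.

Next let $\kappa_t=4\pi\int_{\mathbb H}p_t|B_0|^2dy$. Then $\kappa_t\le Ce^{-t/4}$, and $\int_0^\infty\kappa_t\,dt=1/4\pi$ by (2.6). Since $p_t$ is radial and $r_i$ is antiholomorphic in $y$,
$$\int_X\!\int_{\mathbb H}p_t\overline{B_0}\operatorname{tr}r_i\,dy\,dx=\kappa_t\int_X\operatorname{tr}r_i(x,x)\,dx=\kappa_t\big(\dim\mathcal H-(g-1)N^2\big)=(1-g)\kappa_t.$$
Thus (2.12), and (2.13) with $s=\tau$, give
$$q(t)\ge2(g-1)N^3\kappa_t+E(t)-C(N\tau+\Lambda/N).$$
Integrate over $[0,\tau]$ and insert the result in (2.1). The terms of order $N^3$ cancel, leaving $\frac14\Delta L\ge\Lambda-C\tau(N\tau+\Lambda/N)$. This proves the first inequality of (1.2).

c) *Two heat operator estimates.* Let $\Psi$ be a Lipschitz section of $\operatorname{End}V$, let $s\ge1$, and let $\|\cdot\|_1$ be the trace norm. We claim
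$$\Big|\operatorname{Tr}(\Psi B_s)-\operatorname{Tr}(\Psi e^{-s\Box})-\frac1{4\pi}\int_X\operatorname{tr}\Psi\Big|\le C\sqrt s\int_X\|\nabla\Psi\|_1,\tag{2.14}$$
$$\|[\Psi,B_s]\|_{HS}^2\le Cs\int_X\|\nabla\Psi\|_{HS}^2.\tag{2.15}$$

The expression inside the modulus in (2.14) tends to $0$ as $s\to0$, by the local Riemann–Roch formula. Its derivative in $s$ is $\operatorname{Tr}([D,\Psi]D^*B_s)$. On the diagonal, the kernel of $D^*B_s$ has operator norm at most $C\min(1,s^{-1/2})$. For $s\ge1$ this follows from the spectral theorem and smoothing. For $s\le1$ it holds because the term $\gamma=1$ vanishes by rotation invariance. This proves (2.14).

For (2.15), expand in an eigenbasis of $\mathcal D=D+D^*$ and use
$$(e^{-sx^2}-e^{-sy^2})^2\le Cs(x-y)^2(e^{-x^2}+e^{-y^2}).$$
Now $[\mathcal D,\Psi]$ is Clifford multiplication by $\nabla\Psi$, and $e^{-\mathcal D^2}$ has bounded kernel. This gives (2.15).

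d) *Small eigenvalues.* We show that
$$Z:=\sup_{t\ge\tau/2}t\,h(t)\lesssim\Lambda/N.\tag{2.16}$$
Let $t$ attain the supremum. If $t\le\tau^2$, then (2.16) follows from (2.11). Otherwise $h(t/K)\le Kh(t)$ for every fixed $K\ge1$. Also $t\sigma_1\le1$, since $th(t)$ decreases beyond $1/\sigma_1$, and so $h(t)\ge1/e$. As $q$ decreases and $\Lambda\ge\int_\tau^\infty q$, it suffices to find $s\ge t/C$ with $q(s)\ge Nh(t)/C$.

First suppose $h(t)\le\delta N^2$, with $\delta$ to be chosen. Writing $P=B_s-S_s$ gives
$$\operatorname{Tr}T_k^2\ge\operatorname{Tr}(A_k^2B_{2s})-\tfrac12\|[A_k,B_s]\|_{HS}^2-2\operatorname{Tr}(S_sA_k^2).$$
We have $\int\|A_k\|_{HS}^2=2N$ and $\int\|\nabla A_k\|_{HS}^2=2N\sigma_k$. By (2.14) and (2.15), the first two terms sum to at least $N/4\pi-CNs\sigma_k$. Take $s=t/K$, multiply by $e^{-t\sigma_k}$ and sum. By (2.4),
$$q(t)\ge\frac{Nh(t)}{4\pi}-\frac{CNh(t/2)}K-8\|\psi_t\|_\infty h(t/K)\ge Nh(t)\Big(\frac1{4\pi}-\frac CK-CK\sqrt\delta\Big).$$
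Fix $K$ large and then $\delta$ small. This settles the first case.

Now suppose $h(t)>\delta N^2$, and let $\eta,\theta\in(0,1)$. Since $h(1)\le CN^2$, some $s=2^{-j}t$ with $0\le j\le C/\eta$ has $h(s/2)-h(s)\le\eta N^2$. By Cauchy–Schwarz,
$$\|\nabla\psi_s\|^2\le4\|\psi_s\|_\infty\sum_k\sigma_ke^{-s\sigma_k}\le C\eta N^3/s.$$
Define $Y=\min(\psi_s/(\theta N),1)$ by functional calculus. Lipschitz functions of Hermitian matrices are Lipschitz in the Hilbert–Schmidt norm. Hence
$$\|\nabla Y\|^2\le\frac{C\eta N}{\theta^2s},\qquad\int_X\operatorname{tr}Y\ge\frac{\delta N}C,\qquad\int_X\operatorname{tr}(\psi_s(1-Y))\le C\theta N^2.$$
Let $\Psi$ be right multiplication by $Y$, compressed to $V$. Then $0\le\Psi\le1$ and $\operatorname{tr}\Psi=(N-N^{-1})\operatorname{tr}Y$. Also $\operatorname{Tr}(\Psi e^{-s\Box})=\int\operatorname{tr}(\psi_sY)$ and $h(s)=\int\operatorname{tr}\psi_s$. So (2.14) gives
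$$\int_X\operatorname{tr}(m_2(x,x)Y)=\operatorname{Tr}(\Psi P)\ge\operatorname{Tr}(\Psi B_s)-h(s)\ge\Big(\frac\delta C-C\theta-\frac{C\sqrt\eta}\theta\Big)N^2.$$
Fix $\theta$ and then $\eta$ so that the bracket is positive. Using $\psi_s\ge\theta NY$, then (2.3) and (2.9), we obtain
$$\frac{N^3}C\le\int_X\operatorname{tr}(m_2(x,x)\psi_s)\le N^{3/2}\int_X\sum_\gamma p_s(x,\gamma x)|m_1(x,\gamma x)|\,dx.$$
By Cauchy–Schwarz, the mean value inequality and (2.2), it follows that $\iint p_{s+1}|m_1|^2\ge N^3/C$. Now (2.12), and (2.13) with $s=2$, give $q(s+1)\ge N^3/C-CN^2$. This completes the proof of (2.16).

The definition of $Z$ gives $\sigma_1^{-1}\le\tau+eZ$. Also $h(t)\le\min(Z/t,\,CN^2e^{-\sigma_1t/2})$ for $t\ge\tau/2$. Integrating, we get
$$\sigma_1^{-1}+\int_{\tau/2}^\infty h\lesssim\Lambda/N.\tag{2.17}$$
This contains the third inequality of (1.2).

e) *The gradient of $L$.* For a unit tangent vector $v$, we have $\partial_vL=-\int_0^\infty\partial_vh(t)\,dt/t$. Since $|v(x)|\le C$, the variation of holonomy gives $|\partial_v\operatorname{tr}\rho(\gamma)|\le C\sqrt N\,d(x,\gamma x)$. By (2.3) and (2.11),
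$$|\partial_vh(t)|\le Ct\sqrt{NH(t)}\le Ct\sqrt\Lambda,\qquad t\le\tau/2.$$
By first order perturbation theory and (2.4), the range $t\ge\tau/2$ contributes at most
$$2\sum_k\frac{e^{-\tau\sigma_k/2}}{\sigma_k}|\langle[v,\phi_k],d\phi_k\rangle|\le C\Big(\|\psi_{\tau/2}\|_\infty\int_{\tau/2}^\infty h\Big)^{1/2}\lesssim\sqrt\Lambda.$$
So (1.2) is proved. Finally, (1.3) follows from (1.2) and $\mu(u^2\Delta L)=-2\mu(u\langle\nabla u,\nabla L\rangle)$. ∎

We next consider the Hermitian bundle $\mathcal V_x$ over $M$, for $x\in\mathcal F$. Its fibre consists of the endomorphisms of the fibre at $x$ of the flat $\mathbb C^N$ bundle. We give it the connection for which harmonic forms are horizontal. Differentiating the condition $d^*w=0$ shows that the bracket of horizontal fields $v,w$ has vertical part $2\,dG\sum_i[v_i,w_i]$, with components taken in an orthonormal frame of $X$ (cf. [2]).

The complexified tangent space of $M$ has orthonormal basis $\{b,\bar b\}$, where $\bar b=-b^*$. So the curvature of $\mathcal V_x$ is
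$$\Theta(b,\bar c)F=\pm2[Gu_{bc}(x),F].\tag{2.18}$$
The sign will not matter. Put $|\nabla'F|^2=\sum_b|\nabla_bF|^2$.

For compactly supported $F$, integration by parts gives
$$\mu(|\nabla F|^2)\le2\mu(|\nabla'F|^2)+4\mu(|G\beta(x)|\,|F|^2).$$
Since $\beta(x)=r_1(x,x)-r_2(x,x)$, (2.8) and (2.17) give $|G\beta(x)|\le C(\|G\beta\|+\|\beta\|)\lesssim\Lambda/\sqrt N$. Applying (1.3) to $|F|$, we conclude that
$$\mu(\Lambda|F|^2+|\nabla F|^2)\lesssim\mu(|\nabla'F|^2+N|F|^2).\tag{2.19}$$

For an integer $K\ge1$ put
$$F_\gamma=\frac{\operatorname{tr}(F\rho(\gamma)^{-1})}{\sqrt N},\qquad\vartheta_K=\sum_{n\le K}\frac1n,\qquad w_K(x,\gamma)=\sum_{n\le K}\frac1n\tanh^{2n}\frac{d(x,\gamma x)}2.$$
Call $\rho$ *good* if $\Lambda\le N^{3/2}$. By (2.8) and (2.10), any fixed finite family of the matrices $\rho(\gamma)/\sqrt N$ is orthonormal up to $o(1)$, uniformly over good $\rho$.

**Proposition 2.1.** *Given $K$ and $\varepsilon>0$, there is a finite $\Gamma_0\subset\Gamma$ with the following property. For large $N$, all $x\in\mathcal F$ and all compactly supported Lipschitz sections $F$ of $\mathcal V_x$,*
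$$(2+\varepsilon)\mu(|\nabla'F|^2)\ge\frac N\pi\mu(W_x(F))-\varepsilon N\mu(|F|^2),$$
*where $W_x(F)=\vartheta_K|F|^2-\sum_{\gamma\in\Gamma_0}(\vartheta_K-w_K(x,\gamma))|F_\gamma|^2$.*

**Proof.** Use the disc model centred at $x$, and identify fibres by parallel transport from $x$. Write $b=\sum_nb_ne_n$, so that $b_n=4^n\int_{|y|<1/2}b\,\overline{e_n}$. For $n\le K$, the bundle maps $b\mapsto b_n$ from $\mathcal H$ to $\mathcal V_x$ have norm at most $C$. By (2.8),
$$\Big|\sum_bb_nb_i^*-N\delta_{ni}\Big|+\Big|\sum_bb_n^*b_i-N\delta_{ni}\Big|\le C\sqrt\Lambda.\tag{2.20}$$

a) *Exchange of derivatives.* Put
$$I_n=\Big|\sum_bb_n^*\nabla_bF\Big|^2,\qquad J_n=\sum_{b,c}\operatorname{tr}\big((\nabla_{\bar b}F)^*c_nb_n^*\nabla_{\bar c}F\big),$$
$$\mathcal C_n=\sum_{b,c}\operatorname{tr}\big(F^*c_nb_n^*[Gu_{bc}(x),F]\big),\qquad U_b=\sum_c\nabla_{\bar c}(c_nb_n^*).$$
The last expression is computed in a frame of $\mathcal H$ parallel at the point considered. In both $\mu(I_n)$ and $\mu(J_n)$, integrate by parts the derivative on $F^*$. Subtracting and using (2.18) gives
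$$\mu(I_n-J_n)=\pm2\mu(\mathcal C_n)-\mu\Big(\sum_b\operatorname{tr}\big(F^*U_b\nabla_bF-F^*U_b^*\nabla_{\bar b}F\big)\Big).\tag{2.21}$$
The term $J_n$ pairs the tensor $\sum_cc_n\otimes\nabla_{\bar c}F$ with a permutation of itself. So $|J_n|\le C|\nabla F|^2$.

To bound $U_b$, recall that the Levi-Civita derivative is the harmonic projection of the ordinary derivative along a horizontal lift. The equation $D^*b=0$ involves only the $(0,1)$-part of the connection. Hence, in our frame, the ordinary derivative of $b$ along $c$ vanishes, and the one along $\bar c$ is a fixed multiple of $DGu_{bc}$. Varying the parallel transport in a direction $v$ adds $[\int_x^yv,b(y)]$. This has three consequences.

- We have $\nabla_cb_n=\sum_{i+j=n}\nu_{ij}[c_i,b_j]$, with $i,j\ge1$ and numerical constants $\nu_{ij}$.
- The sum $\sum_c\nabla_{\bar c}c_n$ consists of integrals of $r_1-r_2$ and $DG\beta$ over bounded sets. So its norm is at most $C\sqrt\Lambda$.
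- In any unit direction, the covariant derivative of $b\mapsto b_n$ has norm at most $C(1+\sigma_1^{-1/2})$.

By the first two facts and (2.20) with $i<n$, $U_b$ is a sum of boundedly many terms of two kinds. The first kind is $Yb_j^*$, with $Y$ independent of $b$ and $|Y|\le C\sqrt\Lambda$. The second is a constant times $\sum_cc_nb_j^*c_i^*$. So (2.5) gives
$$\sum_b(|U_bF|^2+|U_b^*F|^2)\le C(N\Lambda+N^2)|F|^2\le CN\Lambda|F|^2.$$
Thus (2.21) implies
$$2\operatorname{Re}\mu(\mathcal C_n)\le\mu(I_n)+C\sqrt N\,\mu(\Lambda|F|^2+|\nabla F|^2).\tag{2.22}$$

b) *The long-time part of $\mathcal C_n$.* Split $G=\int_0^te^{-s\Box}ds+\int_t^\infty e^{-s\Box}ds$, with $t\ge2$ fixed. With $g_k=e^{-t\sigma_k}/\sigma_k$, the second part contributes
$$\sum_kg_k\operatorname{tr}\big(F^*Y_k[\phi_k(x),F]\big),\qquad Y_k=\sum_b(T_kb)_nb_n^*.$$
Put $\Xi=\int_t^\infty\|\psi_s\|_\infty ds$. Then $\sum_kg_k|[\phi_k(x),F]|^2\le4\Xi|F|^2$ and $\sum_kg_kT_k^2\le4\Xi$. By (2.5),
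$$\sum_kg_k|Y_k^*F|^2\le CN\sum_{k,b}g_k|(T_kb)_n^*F|^2\le CN\Xi\sum_b|b_n^*F|^2\le CN^2\Xi|F|^2.$$
So this contribution is at most $CN\Xi|F|^2$ in modulus. By (2.4), (2.11) and (2.17), that is at most
$$\big(CN^2e^{-t/8}+\sqrt N\Lambda\big)|F|^2,$$
with $C$ independent of $t$.

c) *The short-time part.* Let $\mathfrak g_t=\int_0^tp_s\,ds$. The first part of $G$ contributes the integral, against $\mathfrak g_t(x,y)dy$, of
$$\sum_{b,c}\operatorname{tr}\big(F^*c_nb_n^*\,(bc^*F-Fbc^*-c^*bF+Fc^*b)\big),\qquad b=b(y),\ c=c(y).\tag{2.23}$$
Put $\mathcal K_y(Y)=\sum_bb_n^*Yb(y)$, so that $\|\mathcal K_y\|_{HS}\le CN$. The third and fourth terms of (2.23) are
$$-\sum_c\operatorname{tr}(F^*c_n\mathcal K_y(c^*)F)\qquad\text{and}\qquad\sum_c\operatorname{tr}(F^*c_n\mathcal K_y(Fc^*)).$$
By Cauchy–Schwarz in $c$ and (2.5), both are $O(N^{3/2})|F|^2$. The first and second terms are
$$\sum_c\operatorname{tr}(F^*c_n\mathcal K_y(1)c^*F)\qquad\text{and}\qquad-|\mathcal K_y(F)|^2.$$
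These are $O(N^2)|F|^2$ for all $y$ and $\rho$.

Now let $\rho$ be good. The following $o(\cdot)$ terms are uniform in $x\in\mathcal F$ and locally uniform in $y$. By (2.5) and (2.8), the first term is $N^2(|e_n(y)|^2+o(1))|F|^2$. By equivariance and (2.8),
$$\mathcal K_y\big(\rho(\gamma)/\sqrt N\big)=N(\gamma^*e_n)(y)\,\rho(\gamma)/\sqrt N+o(N).$$
Let $\Pi$ be the projection onto the span of $\rho(\Gamma_0)$. It follows that
$$|\mathcal K_y(\Pi F)|^2=N^2\sum_{\gamma\in\Gamma_0}|e_n(\gamma y)|^2|F_\gamma|^2+o(N^2)|F|^2.$$
For any translate $\mathcal F'$ of $\mathcal F$, orthonormality of the $b$'s gives $\int_{\mathcal F'}\|\mathcal K_y\|_{HS}^2dy=\sum_b|b_n|^2=N^2+o(N^2)$. Hence
$$N^{-2}\int_{\mathcal F'}\|\mathcal K_y(1-\Pi)\|_{HS}^2dy=1-\int_{\Gamma_0\mathcal F'}|e_n|^2+o(1).$$
This is as small as we wish when $\Gamma_0$ and then $N$ are large. The integrand is bounded by $CN^2$ and $\mathfrak g_t(x,\cdot)$ is integrable, so the same is true of its integral against $N^{-2}\mathfrak g_t(x,y)dy$.

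Fix $\varepsilon'>0$, and choose $t$, then $\Gamma_0$, then $N$ large. Using b) and (2.6), we obtain
$$4\operatorname{Re}\sum_{n\le K}\mathcal C_n\ge\frac{N^2}\pi W_x(F)-\big(\varepsilon'N^2+C\sqrt N\Lambda\big)|F|^2.\tag{2.24}$$
This also holds when $\rho$ is not good, since then $N^2\le\sqrt N\Lambda$.

d) *Conclusion.* We have $\sum_{n\le K}I_n\le\|\mathcal G\|_{op}|\nabla'F|^2$, where $\mathcal G$ is the block matrix $(\sum_bb_n^*b_i)_{n,i\le K}$. Let $\chi$ be a Lipschitz function of $\|\mathcal G/N-1\|_{op}$ with values in $[0,1]$, equal to $1$ below $\varepsilon'/2$ and to $0$ above $\varepsilon'$. By (2.20), $1-\chi^2\le C\Lambda/N^2$. By (2.5), the third fact in a), and (2.17),
$$|\nabla\chi|^2\le C(1+\sigma_1^{-1})\lesssim\Lambda/N.$$
Apply (2.22) and (2.24) to $\chi F$ and divide by $N$. This gives
$$2(1+\varepsilon')^2\mu(|\nabla'F|^2)\ge\frac N\pi\mu(W_x(F))-\varepsilon'N\mu(|F|^2)-\frac C{\sqrt N}\mu(\Lambda|F|^2+|\nabla F|^2).$$
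The last term is absorbed by (2.19). ∎

**Proof of Theorem 1.3.** a) *Reduction to annuli.* Take $N_j\to\infty$, good $\rho_j$, and unit vectors $a_j\in\mathcal H$. The scalar holomorphic forms $(a_j)_\gamma=N_j^{-1/2}\operatorname{tr}(a_j\rho_j(\gamma)^{-1})$ on $\mathbb H$ are bounded. Along a subsequence, they converge locally uniformly to forms $\zeta_\gamma$.

We have $\zeta_1=0$ and $\eta^*\zeta_{\eta\gamma\eta^{-1}}=\zeta_\gamma$ for $\eta\in\Gamma$. For $\gamma\ne1$, $\zeta_\gamma$ therefore descends to the annulus $X_\gamma$, the quotient of $\mathbb H$ by the centralizer of $\gamma$. Bessel's inequality and unfolding give
$$\sum_{[\gamma]\ne1}\int_{X_\gamma}|\zeta_\gamma|^2=\sum_\gamma\int_{\mathcal F}|\zeta_\gamma|^2\le1,\tag{2.25}$$
where $[\gamma]$ runs over conjugacy classes.

Write $X_\gamma$ as the upper half-plane modulo $z\mapsto e^{l}z$, and put $\theta=\arg z$. Let $\ell_\gamma\ge\ell$ be the translation length of $\gamma$. Then
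$$\sinh\frac{d(z,\gamma z)}2=\frac{\sinh(\ell_\gamma/2)}{\sin\theta},\qquad\zeta_\gamma=\sum_{k\in\mathbb Z}\xi_k\,z^{2\pi ik/l}\frac{dz}z.$$
So $w_K(z,\gamma)$ depends only on $|\theta-\pi/2|$ and $\ell_\gamma$, and increases in both. The modes of $\zeta_\gamma$ are orthogonal for every weight depending only on $\theta$. After symmetrizing about $\pi/2$, the density of the $k$-th mode is proportional to $\cosh(4\pi k(\theta-\pi/2)/l)$. This is also nondecreasing in $|\theta-\pi/2|$. Chebyshev's integral inequality now gives
$$\int_{X_\gamma}w_K|\zeta_\gamma|^2\ge\ell_K\int_{X_\gamma}|\zeta_\gamma|^2,$$
where $\ell_K$ is the mean of $w_K$ over $\theta\in(0,\pi)$ in the case $\ell_\gamma=\ell$. By monotone convergence,
$$\lim_{K\to\infty}\ell_K=\frac1\pi\int_0^\pi\log\Big(1+\frac{\sinh^2(\ell/2)}{\sin^2\theta}\Big)d\theta=\ell.$$
Since $w_K\le\vartheta_K$, (2.25) gives $\liminf_j\int_{\mathcal F}W_x(a_j(x))dx\ge\vartheta_K-(\vartheta_K-\ell_K)=\ell_K$. The sequence was arbitrary. Hence, for large $N$, all $\rho$ and all $a\in\mathcal H$,
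$$\int_{\mathcal F}W_x(a(x))\,dx\ge\big(\ell_K-\varepsilon-CN^{-3/2}\Lambda\big)\|a\|^2.\tag{2.26}$$

b) *Compact support.* Let $\alpha$ be real, Lipschitz and compactly supported. Write its dual vector field as $a+\bar a$, with $a$ a section of $\mathcal H$. As a holomorphic bundle, $\mathcal H$ is the cotangent bundle of $M$, and $\nabla'$ is its $\bar\partial$-operator. The Kähler identities give
$$Q(\alpha)=4\mu(\|\nabla'a\|^2),\qquad\mu(|\alpha|^2)=2\mu(\|a\|^2).$$
As noted above, the ordinary derivative of $a$ along $b$ is already holomorphic. So $(\nabla_ba)(x)=\nabla_b(a(x))$, and $\|\nabla'a\|^2=\int_{\mathcal F}|\nabla'(a(x))|^2dx$.

Apply (2.19) to $F=a(x)$ and integrate over $x$. This gives
$$\mu(\Lambda|\alpha|^2)\lesssim Q(\alpha)+N\mu(|\alpha|^2).\tag{2.27}$$
Do the same with Proposition 2.1, and use (2.26). We obtain
$$\Big(1+\frac\varepsilon2\Big)Q(\alpha)\ge\Big(\frac{\ell_K-\varepsilon}\pi-\varepsilon\Big)N\mu(|\alpha|^2)-\frac C{\sqrt N}\mu(\Lambda|\alpha|^2).$$
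The last term is absorbed by (2.27). Since $K$ and $\varepsilon$ are arbitrary, the theorem holds for such $\alpha$.

c) *The reducible locus.* Let $\varrho=\sqrt{\sigma_1}$. The sets $\{\varrho\ge\delta\}$ are compact for $\delta>0$. Also $|\nabla\varrho|\le C$, because unit harmonic forms are uniformly bounded. Let $\alpha\in L^2(\mu)$ be smooth with $Q(\alpha)<\infty$.

Apply (2.27) to $\min\{1,(\varrho-\delta')^+/\delta\}\,\alpha$ and let $\delta'\to0$. With $\chi_\delta=\min(1,\varrho/\delta)$, we get
$$\mu(\Lambda\chi_\delta^2|\alpha|^2)\lesssim Q(\alpha)+N\mu(|\alpha|^2)+\delta^{-2}\mu(1_{\{\varrho\le\delta\}}|\alpha|^2)<\infty.$$
On $\{\varrho\le\delta\}$ we have $\delta^{-2}=\chi_\delta^2/\sigma_1\lesssim\chi_\delta^2\Lambda/N$, so the last term is absorbed. Letting $\delta\to0$ shows that (2.27) holds for $\alpha$. In particular $\mu(|\alpha|^2/\varrho^2)<\infty$. Therefore the compactly supported forms $\min\{1,(\varrho/\delta-1)^+\}\,\alpha$ converge to $\alpha$ in $L^2$ and in the seminorm $Q^{1/2}$. Now b) applies. ∎

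**Proof of Theorem 1.1.** a) *Lower bound.* Let $A\ge0$ be the self-adjoint operator of the form $\mu(|\nabla f|^2)$ on $W^{1,2}(M,\mu)$. A function $f$ in a bounded spectral subspace of $A$ is smooth, and $d^*df=Af$. Theorem 1.3 for $\alpha=df$ gives
$$\|Af\|^2\ge(\ell/\pi-\varepsilon)N\langle Af,f\rangle.$$
So $A$ has no spectrum in $(0,(\ell/\pi-\varepsilon)N)$. Its kernel consists of the constants, since $M$ is connected. Hence $\lambda_1\ge(\ell/\pi-\varepsilon)N$.

b) *Upper bound.* Let $\gamma$ represent a shortest closed geodesic, which is simple and primitive. Take $f=\operatorname{tr}\rho(\gamma)$. For $a\in\mathcal H$,
$$|\nabla_af|=\sqrt N\Big|\int_x^{\gamma x}a_{\gamma^{-1}}\Big|,\qquad|\nabla_{\bar a}f|=\sqrt N\Big|\int_x^{\gamma x}a_\gamma\Big|.$$
A holomorphic form on $X_\gamma$ with zero mode $\xi_0\,dz/z$ has period $\pm\xi_0\ell$ and squared norm at least $2\pi\ell|\xi_0|^2$. By (2.25), the squares of the two displayed quantities are thus at most $N(\ell/2\pi+o(1))\|a\|^2$ at good $\rho$. So $|\nabla f|^2\le N(\ell/\pi+o(1))$ there, while $|\nabla f|^2\le CN$ everywhere.

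The truncation in step c) above, applied to (1.3) with $u=1$, gives $\mu(\Lambda)\lesssim N$. Hence the good set has measure $1-o(1)$, and
$$\mu(|\nabla f|^2)\le N(\ell/\pi+o(1)).$$

It remains to bound the variance. Sengupta's theorem [14] says that, on continuous conjugation invariant functions, $\mu$ is the limit as $t\to0$ of the probability measures on $SU(N)^{2g}$ with density proportional to the heat kernel of $SU(N)$ at $\prod_i[A_i,B_i]$. Choose standard generators so that $\rho(\gamma)$ is either $A_1$ or $\prod_{i\le j}[A_i,B_i]$ with $0<j<g$. By Schur orthogonality, the conjugacy class of $\rho(\gamma)$ has density, with respect to Haar measure, proportional to
$$\sum_\chi\frac{|\chi|^2}{\chi(1)^{2g-2}}\qquad\text{or}\qquad\Big(\sum_\chi\frac{\chi}{\chi(1)^{2j-1}}\Big)\Big(\sum_\chi\frac{\bar\chi}{\chi(1)^{2(g-j)-1}}\Big),$$
respectively. Here $\chi$ runs over the irreducible characters.

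By [8; Theorem 2], $\sum_\chi\chi(1)^{-2}\to1$ as $N\to\infty$. So both densities tend to $1$ in $L^1$. The trace of a Haar matrix tends in law to a standard complex Gaussian [6]; this holds for $SU(N)$ because its moments of order less than $N$ agree with those for $U(N)$. Hence $\liminf\operatorname{Var}_\mu(f)\ge1$. Applying (1.1) to the real and imaginary parts of $f$ gives $\limsup\lambda_1/N\le\ell/\pi$. ∎

## 3. Spectral gap for the representation variety in $SU(N)^{2g}$

In random matrix theory one usually differentiates with respect to the matrices themselves. Fix standard generators of $\Gamma$. Let $\nu$ be the conjugation invariant probability measure on
$$\Big\{(A_i,B_i)\in SU(N)^{2g}:\ \prod_i[A_i,B_i]=1\Big\}$$
which projects to $\mu$. Give $SU(N)^{2g}$ the Hilbert–Schmidt metric.

**Theorem 3.1.** *There are $C$ and $N_0$, depending only on $g\ge2$, such that for $N\ge N_0$ and every smooth $F$ on $SU(N)^{2g}$,*
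$$\operatorname{Var}_\nu(F)\le\frac CN\,\nu(|\nabla F|^2).$$

**Proof.** Fix a hyperbolic surface $X$ of genus $g$. Let $\bar F$ be the average of $F$ under simultaneous conjugation. Then $\operatorname{Var}_\nu(F)$ is $\operatorname{Var}_\mu(\bar F)$ plus the mean variance of $F$ along the orbits.

A unit tangent vector of $M$ moves each generator with speed at most $C$. So the gradient of $\bar F$ on $M$ is at most $C$ times its gradient on $SU(N)^{2g}$. Theorem 1.1 and Jensen's inequality give $\operatorname{Var}_\mu(\bar F)\le CN^{-1}\nu(|\nabla F|^2)$.

Each orbit map $SU(N)\to SU(N)^{2g}$ is $2\sqrt{2g}$-Lipschitz, and $SU(N)$ has gap $(N^2-1)/N$. This gives the same bound for the variance along the orbits. ∎

**Example 3.1.** For $F=\operatorname{Re}\operatorname{tr}A_1$ we have $|\nabla F|^2\le N$. The proof of Theorem 1.1 b) gives $\liminf\operatorname{Var}_\nu(F)\ge1/2$. So the order $1/N$ in Theorem 3.1 cannot be improved.

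## References

1. Atiyah, M. F. and Bott, R., *The Yang–Mills equations over Riemann surfaces*, Phil. Trans. R. Soc. London A **308** (1983), 523–615.
2. Atiyah, M. F. and Singer, I. M., *Dirac operators coupled to vector potentials*, Proc. Nat. Acad. Sci. USA **81** (1984), 2597–2600.
3. Bakry, D., Barthe, F., Cattiaux, P. and Guillin, A., *A simple proof of the Poincaré inequality for a large class of probability measures*, Electron. Commun. Probab. **13** (2008), 60–66.
4. Dahlqvist, A., *Large N limit of Wilson loops on orientable closed surfaces in the light of Koike–Schur–Weyl duality and spin networks*, arXiv:2603.11374 (2026).
5. Davies, E. B., *Heat Kernels and Spectral Theory*, Cambridge Univ. Press, 1989.
6. Diaconis, P. and Shahshahani, M., *On the eigenvalues of random matrices*, J. Appl. Probab. **31A** (1994), 49–62.
7. Goldman, W. M., *The symplectic nature of fundamental groups of surfaces*, Adv. Math. **54** (1984), 200–225.
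8. Guralnick, R., Larsen, M. and Manack, C., *Low degree representations of simple Lie groups*, Proc. Amer. Math. Soc. **140** (2012), 1823–1834.
9. Kogut, J. and Susskind, L., *Hamiltonian formulation of Wilson's lattice gauge theories*, Phys. Rev. D **11** (1975), 395–408.
10. Magee, M., *Random unitary representations of surface groups I: Asymptotic expansions*, Comm. Math. Phys. **391** (2022), 119–171.
11. Magee, M., *Random unitary representations of surface groups II: The large n limit*, Geom. Topol. **29** (2025), 1237–1281.
12. Matsushima, Y., *On the first Betti number of compact quotient spaces of higher-dimensional symmetric spaces*, Ann. of Math. **75** (1962), 312–330.
13. Quillen, D., *Determinants of Cauchy–Riemann operators over a Riemann surface*, Funct. Anal. Appl. **19** (1985), 31–34.
14. Sengupta, A. N., *The volume measure for flat connections as limit of the Yang–Mills measure*, J. Geom. Phys. **47** (2003), 398–426.
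15. Shen, H., Zhu, R. and Zhu, X., *A stochastic analysis approach to lattice Yang–Mills at strong coupling*, Comm. Math. Phys. **400** (2023), 805–851.
16. Wang, F. Y., *Existence of the spectral gap for elliptic operators*, Ark. Mat. **37** (1999), 395–407.
17. Witten, E., *On quantum gauge theories in two dimensions*, Comm. Math. Phys. **141** (1991), 153–209.
18. Zograf, P. G. and Takhtajan, L. A., *On the geometry of moduli spaces of vector bundles over a Riemann surface*, Math. USSR-Izv. **35** (1990), 83–100.
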